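# The Drossel–Schwabl forest fire beyond the critical time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Drossel–Schwabl model on $\mathbb Z^2$, trees grow at rate 1, and lightning strikes each site at rate $\zeta$ and burns its cluster. Start from the empty lattice, and let $t_c$ be the time at which growth alone would percolate. Van den Berg and Brouwer asked whether, for every $t>t_c$, the origin burns by time $t$ with non-vanishing probability as $\zeta\to0$. We show that the answer is no. There is $\delta>0$ such that, for $t\in(t_c,t_c+\delta]$, this probability lies between two negative powers of $\log(1/\zeta)$. If burnt sites do not recover, the same holds for all $t>t_c$. The proof uses neither conformal invariance nor values of critical exponents.

## 1. Introduction

Give each site of $\mathbb Z^2$ a Poisson *growth* clock of rate 1 and a Poisson *ignition* clock of rate $\zeta$, all independent. A *forest fire process* on $V\subseteq\mathbb Z^2$ is a family of occupied sets $\eta_t\subseteq V$, with càdlàg coordinates and $\eta_0=\emptyset$, which changes exactly as follows.

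- When the growth clock of a vacant site rings, the site becomes occupied.
- When the ignition clock of an occupied site rings, its occupied cluster becomes vacant. We call this cluster a *fire*.

This is the continuous-time Drossel–Schwabl model [8]. For finite $V$ it is a Markov chain, and for $V=\mathbb Z^2$ it was constructed by Dürre [9]. We do not need uniqueness. In the variant *without recovery*, burnt sites stay vacant forever.

Define $t_c$ by $1-e^{-t_c}=p_c$, the site percolation threshold. Write $B_r(x)$ for the $\ell^\infty$ ball, $B_r=B_r(0)$ and $A(r,R)=B_R\setminus B_r$.

### Previous results

Van den Berg and Brouwer [1, Open Problem 1.1] asked whether, for all $t>t_c$,
$$\limsup_{\zeta\to0}\ \limsup_{n\to\infty}\ \mathbb P(0\text{ burns by time }t\text{ in the process on }B_n)>0 .$$
The heuristic for a positive answer is that otherwise the forest would look like supercritical percolation, whose infinite cluster would burn at once. They proved that the answer is yes on the directed binary tree.

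On $\mathbb Z^2$, their work and that of Kiss, Manolescu and Sidoravicius [11] give a time $t>t_c$ with two properties. A fixed box is unlikely to be hit by two fires by time $t$, and the probability that it is hit at all has lower limit at most $1/2$. To my knowledge this is the best previous result on the question.

More is known for modified models on the triangular lattice.

- Van den Berg, Kiss and Nolin [2] showed that the origin is unlikely to freeze in volume-frozen percolation.
- Van den Berg and Nolin [4] considered the model without lightning in which clusters burn on reaching size $N$. They showed that the probability of burning by time $t_c+\delta$ tends to 0, with no rate. They posed the Drossel–Schwabl case as an open problem [4, Question 3]. Ignitions from the boundary only are treated in [5].
- With Poisson lightning but without recovery, van den Berg and Nolin [3] found a sequence of exceptional box sizes. Lam and Nolin [12] showed that of order $\log\log(1/\zeta)$ fires surround the origin. These papers do not determine whether the burning probability vanishes in the whole plane, even without recovery.

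### New results

Throughout, $\ell=\log(1/\zeta)$.

**Theorem 1.** *There is $\delta>0$ with the following property. For every $t_*\in(t_c,t_c+\delta]$ there are $c,C,\zeta_0>0$ such that, for $\zeta<\zeta_0$ and every forest fire process on any $V\supseteq B_{\zeta^{-3}}$,*
$$\ell^{-C}\le \mathbb P(0\text{ burns by time }t_*)\le \ell^{-c}.$$
*The upper bound also holds for the event that some site of $B_{\exp(\ell^c)}$ burns by time $t_*$.*

**Theorem 2.** *Without recovery, the same conclusions hold for every $t_*\in(t_c,\infty)$.*

Theorem 1 answers the question of [1] negatively. Up to time $t_c+\delta$ the local limit of the model is Bernoulli percolation, which is supercritical after $t_c$. The heuristic above fails because the clusters that look infinite are too small to be struck.

**Corollary 3.** *Fix $t\in(t_c,t_c+\delta)$, take $V$ as above, and let $\mathcal C_t$ be the cluster of $0$ in $\eta_t$. For some $c>0$, as $\zeta\to0$:*

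1. *$\mathbb P(|\mathcal C_t|\ge e^{\ell^c})$ tends to the percolation probability $\theta(1-e^{-t})>0$.*
2. *$\mathbb P(|\mathcal C_t|\ge \zeta^{-1}\ell^{-c})\to0$, provided the ignitions after time $t$ are independent of $\eta_t$ (which is automatic for finite $V$).*
3. *With probability tending to 1, at least $c\log\log(1/\zeta)$ distinct fires surround the origin by time $t$.*

We do not treat the model with recovery at later times or in its stationary regime.

### Method

The obstacle identified in [4] is the combined effect of recoveries and of small fires at all scales. We remove the small fires by a comparison theorem (Proposition 3.2). We plant a closed circuit around each small fire, and show by relative entropy that the planted circuits cannot be detected from the large clusters. After this, the recovery estimate of [11] can be used unchanged.

We then argue backwards in time. A fire at the origin forces an earlier fire at a larger scale, in a prescribed time window. That fire forces a still earlier one, and so on for about $\log\ell$ steps. The logarithmic widths of the windows stay tight. Whenever a window has bounded width, fresh clocks have a positive chance of making the required fire impossible. This replaces the deconcentration analysis of [2, 4].

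The recursion between scales is that of [3, 12]. Protecting an open circuit by a closed one is an idea from [1].

## 2. Percolation inputs

Fix $t_*>t_c$. Constants $c,C>0$, including those implicit in $\asymp$, depend only on $t_*$ unless indicated. We take $\zeta$ small.

Let $\omega_t\subseteq\mathbb Z^2$ be the set of sites whose growth clock has rung by time $t$. Its sites are *open* and the others *closed*. It is Bernoulli percolation, and $\eta_t\subseteq\omega_t$. For a set $D$, let $\bar D$ be $D$ together with its neighbours. Call $A(r,R)$ *blocked at time $t$* if it contains a $*$-connected circuit around $B_r$ that is closed in $\omega_t$.

Let $\pi_j(r,R)$, for $j=1,2,4$, be the critical probability of $j$ arms across $A(r,R)$. The arm is open for $j=1$, and the arms alternate otherwise. Put $\pi_j(R)=\pi_j(1,R)$. We use the standard theory of planar percolation: RSW estimates, arm separation and Kesten's scaling relations [10, 13]. In particular, $\pi_j(r,R)\asymp\pi_j(R)/\pi_j(r)$, and
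$$\pi_1(r,R)\ge c(r/R)^{1/2},\qquad \pi_4(r,R)\ge c(r/R)^{2-c},\qquad \pi_2(r,R)\le C(r/R)^c\pi_1(r,R).\tag{2.1}$$
We also need Garban's inequality [14, Appendix B]; see also [6]:
$$\pi_4(r,R)\le C\,(r/R)\,\pi_2(r,R)^{1/2}.\tag{2.2}$$
A proof for site percolation is included in Section 3.

We parametrize time by correlation length. For $m\ge1$ put
$$\varepsilon(m)=c_*\int_m^\infty\frac{dr}{r^3\pi_4(r)},\qquad t(m)=t_c+\varepsilon(m),$$
with $c_*$ chosen so that $t(1)=t_*$. The function $t(m)$ is strictly decreasing, and
$$\varepsilon(m)\asymp\varepsilon(m)-\varepsilon(2m)\asymp \frac1{m^2\pi_4(m)}.$$
By Kesten's relation, the correlation length at times $t_c\pm\varepsilon(m)$ is of order $m$. The standard near-critical estimates then read as follows.

**(P1)** Let $t\le t(m)$ and $1\le r\le R\le2m$. The probability that $A(r,R)$ is not blocked at time $t$ is at most $C\pi_1(r,R)\le C(r/R)^c$. For $1\le r\le Mm$, the annulus $A(r,2r)$ is blocked with probability at least $c(M)>0$.

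**(P2)** At time $t(m)$ we have $\mathbb P(0\leftrightarrow\infty)\asymp\pi_1(m)$, and a closed $*$-path joins $B_m$ to $B_n^c$ with probability at most $Ce^{-cn/m}$.

**(P3)** At times $t\le t_c-\varepsilon(m)$ we have $\mathbb P(0\leftrightarrow B_n^c)\le C\pi_1(m)e^{-cn/m}$ for $n\ge m$.

Define the increasing function
$$\Psi(m)=\big(\zeta\,\varepsilon(m)\,\pi_1(m)\big)^{-1/2}.$$
Then $\Psi(1)\asymp\zeta^{-1/2}$. By (2.1) and (2.2), there is $\alpha\in(0,1/2)$ such that, for $1\le m\le M$,
$$\frac{\varepsilon(m)}{\varepsilon(M)}\ge c\Big(\frac Mm\Big)^{2\alpha},\qquad c\Big(\frac Mm\Big)^{\alpha}\le\frac{\Psi(M)}{\Psi(m)}\le C\Big(\frac Mm\Big)^{3/4}.\tag{2.3}$$
In particular,
$$\Psi(m)\ge m\quad\Longrightarrow\quad m\le C\zeta^{-2}.\tag{2.4}$$

For an ignition at site $x$ and time $s$, let $\Gamma(x,s)$ be the cluster of $x$ in $\omega_s$. It contains the resulting fire, if there is one. Call the ignition, and its fire, *$m$-small* if $\Gamma(x,s)\subseteq B_m(x)$. An *$m$-spark* is an ignition at a time $s\le t(m)$ that is not $m$-small. If $m\le M$, every $M$-spark is an $m$-spark.

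**Lemma 2.1.** *The expected number of $m$-sparks at a given site is at most $C\Psi(m)^{-2}$.*

*Proof.* The expectation equals $\zeta\int_0^{t(m)}\mathbb P(0\leftrightarrow B_m^c\text{ in }\omega_s)\,ds$. By (P1), times $s\ge t_c-\varepsilon(m)$ contribute at most $C\varepsilon(m)\pi_1(m)$ to the integral. By (P3), times with $\varepsilon(2^{-j}m)\le t_c-s\le\varepsilon(2^{-j-1}m)$ contribute at most $C^{j+1}e^{-c2^j}\varepsilon(m)\pi_1(m)$, which is summable in $j$. Times $s\le t_c-\varepsilon(2)$ contribute at most $Ce^{-cm}$. ∎

## 3. Small fires are invisible

Let $\xi_t^m$ be $\omega_t$ with the sets $\Gamma(x,s)$ removed, for all $m$-small ignitions with $s\le t$. Whether $y\in\xi^m_t$ depends only on the clocks in $B_{3m}(y)$ up to time $t$. An open site of $V$ that has never burnt is occupied. So for $U\subseteq V$:
$$\text{if all fires meeting $U$ up to time $t$ are $m$-small, then }\ \xi_t^m\cap U\subseteq\eta_t.\tag{3.1}$$

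The next lemma uses relative entropy along an exploration, in the manner of Dewan and Muirhead [7].

**Lemma 3.1 (planting).** *Let $\omega$ be Bernoulli percolation on a finite set. Let $Q_i$ be disjoint blocks of sites, and let $E_i$ be a decreasing event depending on $Q_i$, with $\mathbb P(E_i)\ge\kappa$. Let $I$ be a random set of indices, independent of $\omega$, containing each $i$ independently with probability $u_i\le u\le1/2$.*

*One can construct $\omega'\subseteq\omega$, with $\omega'\in E_i$ for all $i\in I$, such that the following holds. If a function $F$ is computed by an algorithm that reads sites one at a time, and $\mathcal N$ is the number of blocks it visits on input $\omega$, then*
$$d_{TV}\big(F(\omega),F(\omega')\big)\le u\sqrt{\mathbb E[\mathcal N]/\kappa}.$$

*Proof.* Let $P_i$ be the law of $\omega$ on $Q_i$. By the Harris inequality, $P_i$ dominates $P_i(\cdot\mid E_i)$. For each $i\in I$, independently, use a monotone coupling to replace $\omega\cap Q_i$ by a smaller configuration with the conditioned law. Call the result $\omega'$.

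After averaging over $I$, the blocks of $\omega'$ are independent. Block $i$ has a law $P_i'$ with density $g_i=1-u_i+u_i\mathbf 1_{E_i}/P_i(E_i)\ge1/2$ with respect to $P_i$. Hence
$$D_{KL}(P_i\|P_i')\le \int\Big(\frac1{g_i}-1\Big)dP_i=\int\frac{(g_i-1)^2}{g_i}\,dP_i\le \frac{2u^2}\kappa .$$
Let the algorithm read a whole block on its first visit. By the chain rule, the relative entropy between its transcripts on $\omega$ and on $\omega'$ is
$$\sum_i\mathbb P(Q_i\text{ is visited on input }\omega)\,D_{KL}(P_i\|P_i')\le 2u^2\,\mathbb E[\mathcal N]/\kappa .$$
Pinsker's inequality finishes the proof. ∎

We always use the blocks $Q_z=B_{4r}(z)$, with $z$ in a translate of $9r\mathbb Z^2$, and the events $E_z=\{z+A(2r,4r)\text{ is blocked}\}$.

*Proof of (2.2).* We may take integers $r$ and $R\ge100r$. Work at $p_c$, with $z\in 9r\mathbb Z^2\cap B_R$ and all $u_z=u$. Let $F$ indicate an open left–right crossing of $B_{2R}$, computed by exploring the interface. Then $\mathbb E\mathcal N\le C(R/r)^2\pi_2(r,R)$.

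Let $p_z$ be the probability that a crossing exists and every crossing meets $B_{2r}(z)$. Arm separation and RSW give $p_z\ge c\pi_4(r,R)$. A crossing in $\omega'$ avoids $B_{2r}(z)$ for all $z\in I$, so
$$\sum_z\mathbb P(I=\{z\})\,p_z\le \mathbb EF(\omega)-\mathbb EF(\omega')\le Cu\,(R/r)\,\pi_2(r,R)^{1/2}.$$
Divide by $u$ and let $u\to0$. ∎

For a set $S$, let $\mathcal K_m(S)$ be the union of its connected components of diameter at least $m$.

**Proposition 3.2.** *Let $1\le m\le n$, $t\in[t_c,t(m)]$ and $U\subseteq B_n$. For every increasing family $\mathcal A$ of subsets of $U$,*
$$\mathbb P(\xi^m_t\cap U\in\mathcal A)\ \ge\ \mathbb P\big(\mathcal K_m(\omega_t\cap U)\in\mathcal A\big)-C\,\frac{n^2}{\Psi(m)^2}.$$

*Proof.* We may assume that $n/\Psi(m)$ is small.

**Step 1: independent holes.** This step is a version of [3, Lemma 6.2]. Only ignitions in $B_{2n}$ whose clusters lie in $\Lambda=B_{3n}$ affect $\xi^m_t\cap U$. List all ignitions in $B_{2n}\times[0,t]$ as $(x_i,s_i)$, in *decreasing* order of time: $s_1>\dots>s_N$.

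Take independent copies $\tau^0,\dots,\tau^N$ of the field of first growth times on $\Lambda$. Let the *hole* $H_i$ consist of $x_i$, its cluster in $\{\tau^i\le s_i\}$, and the neighbours of that cluster.

We build the true field $\tau$ of first growth times from these copies. Start with $Z_0=\emptyset$. If $x_i\in Z_{i-1}$, put $Z_i=Z_{i-1}$. Otherwise explore the cluster of $x_i$ in $\{\tau^i\le s_i\}\setminus Z_{i-1}$. Set $\tau=\tau^i$ on the sites read, and add these sites to $Z_{i-1}$ to form $Z_i$. At the end set $\tau=\tau^0$ on $\Lambda\setminus Z_N$.

Each site receives a fresh value, so $\tau$ has the correct law given the ignitions. Also $Z_N\subseteq\bigcup_iH_i$.

Since the $s_i$ decrease, any site of $Z_i$ with $\tau\le s_i$ has all its neighbours in $\Lambda$ inside $Z_i$. So the cluster of $x_i$ in $\{\tau\le s_i\}$ lies in $Z_i$. With $\omega=\{\tau^0\le t\}\cap U$, we obtain
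$$\xi_t^m\cap U\supseteq\omega\setminus\bigcup_iH_i .$$
The triples $(x_i,s_i,H_i)$ form a Poisson process independent of $\omega$.

**Step 2: sorting the holes.** The *class* of $H_i$ is the least $r\in\{1,2,4,\dots\}$ with $H_i\subseteq B_r(x_i)$. By Lemma 2.1, for $r\le m$ the holes of class at least $r$ have intensity at most $C\Psi(r)^{-2}$ per site. (For bounded $r$, use $\zeta t_*\le C\Psi(1)^{-2}$.) So, outside an event of probability $Cn^2/\Psi(m)^2$, no hole has class above $m/10$.

For $r\le m/10$, assign each hole of class $r$ to the point $z\in r\mathbb Z^2$ with $x_i\in z+[0,r)^2$. The hole then lies in $B_{2r}(z)$. Split the holes of class $r$ into 81 families according to $z$ modulo $9r\mathbb Z^2$. All these families are independent. Within a family, the points $z$ receive holes independently, each with probability at most
$$u=\frac{Cr^2}{\Psi(r)^2}\asymp\frac{m^2}{\Psi(m)^2}\cdot\frac{\pi_4(r,m)}{\pi_1(r,m)}.$$
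By (2.3) and our initial assumption, $u\le1/2$.

**Step 3: removing one family.** Let $Y$ be the union of the holes in one family of class $r$, and write $\mathcal K=\mathcal K_m$. Extend $\omega$ by independent sites outside $U$, and apply Lemma 3.1 with $I$ the set of $z$ that receive a hole. By (P1), $\kappa\ge c$. Restrict the resulting $\omega'$ to $U$.

Every cluster of $\omega'$ meeting $Y$ has diameter at most $8r<m$. Therefore
$$\mathcal K(\omega')\subseteq\mathcal K(\omega\setminus Y).\tag{3.2}$$

We can compute $\mathcal K(\omega)$ by exploring the clusters that meet a grid of horizontal and vertical lines of spacing $\lceil m\rceil$. By (P1) and (2.1), a block at distance $d$ from the grid is visited with probability at most
$$C\pi_1(r,d\vee r)\le C\pi_1(r,m)\Big(\frac m{d\vee r}\Big)^{1/2}.$$
Summing over blocks gives $\mathbb E\mathcal N\le C(n/r)^2\pi_1(r,m)$. By (2.1) and (2.2),
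$$d_{TV}\big(\mathcal K(\omega),\mathcal K(\omega')\big)\le \frac{Cnm}{\Psi(m)^2}\cdot\frac mr\cdot\frac{\pi_4(r,m)}{\pi_1(r,m)^{1/2}}\le \frac{Cnm}{\Psi(m)^2}\Big(\frac rm\Big)^c=:e_r.$$
Together with (3.2), this shows that for every increasing $g$ with values in $[0,1]$,
$$\mathbb E\,g(\mathcal K(\omega\setminus Y))\ge\mathbb E\,g(\mathcal K(\omega))-e_r.\tag{3.3}$$

**Step 4: iteration.** List the families as $Y_1,Y_2,\dots$. For any sets $S,Y$ we have $\mathcal K(\mathcal K(S)\setminus Y)=\mathcal K(S\setminus Y)$. Apply (3.3) to $Y_j$ with
$$g(S)=\mathbb P\big(\mathcal K(S\setminus(Y_1\cup\dots\cup Y_{j-1}))\in\mathcal A\big).$$
This shows that removing $Y_j$, in addition to the earlier families, costs at most $e_r$ in probability. The sum of $81e_r$ over dyadic $r\le m$ is at most $Cn^2/\Psi(m)^2$. ∎

## 4. Seals

Suppose a finite connected set $D$ is occupied at time $t$. It stays occupied until the first later time $T\le\infty$ at which a fire meets it. If $T$ is finite, all of $D$ burns then, and **all of $\bar D$ is vacant at time $T$**.

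A *$t$-seal in $A(r,R)$* is a connected set $D\subseteq A(r,R)$ such that:

- $D$ contains a circuit surrounding $B_r$;
- every path from $B_r$ to $B_R^c$ contains a site of $\bar D$ whose growth clock does not ring during $(t,t_*]$.

For the model without recovery, we drop the second condition. Apart from this and the restriction on $t_*$ in Lemma 4.2, the proofs of Theorems 1 and 2 are identical.

If a $t$-seal is contained in $\eta_t$ and next burns at time $T$, we say that it *closes at time $T$*. The definitions give the following.

**Lemma 4.1.** *If a seal in $A(r,R)$ closes at time $T$, no fire during $(T,t_*]$ meets both $B_r$ and $B_R^c$.* ∎

Seals exist by the following result.

**Theorem** (Kiss–Manolescu–Sidoravicius [11, Theorem 4]). *There are $\delta_0,c,C>0$ with the following property. Consider critical site percolation on $[-3n,3n]\times[0,n]$. Let $\chi$ be the set of sites connected within this rectangle to both its left and right sides. Let $\sigma$ be an independent Bernoulli set of density $\delta_0$. The probability that $\chi\ne\emptyset$ and some vertical crossing of $[-2n,2n]\times[0,n]$ avoids $\bar\chi\setminus\sigma$ is at most $Cn^{-c}$.*

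Here the vertical crossing is any lattice path. Choose $\delta>0$ with $1-e^{-\delta}\le\delta_0$. In the model with recovery, assume from now on that $t_*\le t_c+\delta$.

**Lemma 4.2.** *For $1\le r\le R$, the set $\omega_{t_c}$ contains a $t_c$-seal in $A(r,R)$ with probability at least $1-C(r/R)^c$.*

*Proof.* Consider $[-3n,3n]\times[n,2n]$ and its three rotations about the origin. By RSW and Harris, with probability at least $c$ all four are crossed lengthwise in $\omega_{t_c}$. The union $D$ of the four sets $\chi$ is then connected and contains a circuit around $B_{n-1}$.

Any path from $B_{n-1}$ to $B_{3n}^c$ crosses $[-2n,2n]\times[n,2n]$, or one of its rotations, in the short direction. Apply the theorem with $\sigma$ the set of sites having a growth ring in $(t_c,t_*]$. For large $n$, it follows that $D$ is a $t_c$-seal in $A(n-1,3n)$ with probability at least $c/2$.

These events are independent in disjoint annuli, which gives the lemma. Without recovery only RSW is needed, and $t_*$ is arbitrary. ∎

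For $m\ge1$, $W\ge100$ and $n\ge W^2m$, define two events. Here $c_0>0$ is a small constant.

- $\mathsf S(m,W)$: the set $\xi^m_{t_c}$ contains a $t_c$-seal in $A(4m,Wm)$.
- $\mathsf G(m,W,n)$: the set $\xi^m_{t(m)}\cap A(4m,n)$ contains a connected set $G$ that includes a $t(m)$-seal in $A(4m,Wm)$ and at least $c_0n^2\pi_1(m)$ sites of $A(n/4,n/2)$.

These events depend only on clocks in $A(m,2Wm)$ and $A(m,2n)$ respectively. They involve ignitions only up to times $t_c$ and $t(m)$ respectively. We choose the sets in question by a fixed rule.

**Lemma 4.3.**
$$\mathbb P(\mathsf S(m,W)^c)\le CW^{-c}+C\frac{(Wm)^2}{\Psi(m)^2},\qquad \mathbb P(\mathsf G(m,W,n)^c)\le CW^{-c}+C\frac{n^2}{\Psi(m)^2}.$$

*Proof.* Let $t=t_c$ or $t=t(m)$ respectively. Condition on the growth rings after time $t$, which are independent of $\omega_t$ and $\xi^m_t$. Each event is then increasing, and is witnessed by a connected set of diameter at least $m$. By Proposition 3.2, it suffices to prove the bound $CW^{-c}$ with $\omega_t$ in place of $\xi_t^m$. For $\mathsf S$ this is Lemma 4.2.

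For $\mathsf G$, note that a $t_c$-seal is also a $t$-seal. By Lemma 4.2 and (P2), with probability at least $1-CW^{-c}$ the set $\omega_t$ contains:

- a $t$-seal in $A(\sqrt Wm,Wm)$;
- circuits around the origin in $A(n/8,n/4)$ and in $A(n/2,n)$;
- a path from $B_{\sqrt Wm}$ to infinity.

In that case every site of the infinite cluster in $A(n/4,n/2)$ is joined to the seal within $A(4m,n)$. It remains to count these sites.

Put $d=\sqrt{nm}$, and let $X$ count the $x\in A(n/4,n/2)$ with $x\leftrightarrow B_d(x)^c$. Then $\mathbb EX\ge cn^2\pi_1(m)$. The events at $x$ and $y$ are independent if $\|x-y\|>2d+2$. For $x\ne y$, they both occur with probability at most $C\pi_1(\|x-y\|\wedge m)^2$. By (2.1), $\operatorname{Var}X\le Cn^2d^2\pi_1(m)^2$. So $X\ge\mathbb EX/2$ with probability at least $1-Cm/n$.

If a counted site $x$ lies in a finite cluster, it is surrounded by a closed $*$-circuit leaving $B_d(x)$. By Harris and (P2), the expected number of such sites is at most $Ce^{-cd/m}\mathbb EX$. Since $d/m\ge W$, Markov's inequality finishes the proof. ∎

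For $1\le m'\le m/2$, let $\mathsf T(m,W,n;m')$ be the event that $\mathsf G(m,W,n)$ occurs and some site of $G\cap A(n/4,n/2)$ is ignited during $(t(m),t(m')]$. We call this ignition a *trigger*.

Condition on all growth clocks, and on all ignitions outside $A(n/4,n/2)\times(t(m),t(m')]$. On $\mathsf G(m,W,n)$, a trigger has conditional probability at least
$$1-\exp\Big(-c\,\frac{n^2}{\Psi(m)^2}\cdot\frac{\varepsilon(m')}{\varepsilon(m)}\Big).\tag{4.1}$$
If there is a trigger and $G\subseteq\eta_{t(m)}$, then the seal in $G$ closes by time $t(m')$.

## 5. The upper bound

For $1\le a\le b$, let $\mathsf R(a,b)$ be the event that a fire caused by an $a$-spark meets $B_b$ at a time in $(t(b),t(a)]$. This is the only event in this section that refers to $\eta$. All the others are determined by the clocks.

### 5.1 One step backwards

Suppose that $W\ge100$ and $\mu,\rho$ satisfy
$$\mu\ge2b,\qquad W^2\mu\le\rho\le W^{-3}\Psi(\mu),\qquad W^2\mu\le\Psi(a),\qquad\Psi(\mu)\le\zeta^{-3}.\tag{5.1}$$
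Let $\mathsf E(W,\mu,\rho)$ be the intersection of the following events:

- (i) $\mathsf T(\mu,W,\rho;b)$;
- (ii) $\mathsf S(\rho,W)$;
- (iii) $A(W\rho,W^2\rho)$ is blocked at time $t(W^3\rho)$;
- (iv) there is no $\mu$-spark in $A(3\mu,W^2\rho)$;
- (v) there is no $a$-spark in $A(3\mu,\Psi(a)/W)$ during $(t(b),t(a)]$.

This event depends only on clocks in $A(b,\Psi(\mu))$. By (P1) and Lemmas 2.1 and 4.3, all its requirements other than the trigger hold with probability at least $1-CW^{-c}$. None of those requirements involves ignitions during $(t(\mu),t(b)]$. So (4.1) gives
$$\mathbb P(\mathsf E(W,\mu,\rho))\ge(1-CW^{-c})\Big[1-\exp\Big(-c\frac{\rho^2}{\Psi(\mu)^2}\cdot\frac{\varepsilon(b)}{\varepsilon(\mu)}\Big)\Big].\tag{5.2}$$

**Lemma 5.1.** *Suppose $\mathsf E(W,\mu,\rho)$ occurs and there is no $a$-spark in $B_{3\mu}$. Let $D$ be the seal in (ii), and let $J$ be the set of sites on or inside its circuit.*

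1. *$D\subseteq\eta_{t_c}$, and its closing time $T$ satisfies $T>t(W^3\rho)$.*
2. *If $t<T$, $t\le t(\mu)$ and $m\ge\mu$, then $\xi^m_t\cap J\subseteq\eta_t$.*
3. *Either $T\le t(\mu)$, or the seal in (i) closes during $(t(\mu),t(b)]$.*
4. *Suppose $\mathsf R(a,b)$ also occurs. Then no seal in an annulus $A(r,R)$ with $b\le r<R\le\Psi(a)/W$ closes by time $t(b)$. Moreover $T\le t(\mu)$.*

*Proof.* By (iv) and the hypothesis, all ignitions in $B_{W^2\rho}$ up to time $t(\mu)$ are $\mu$-small.

1. By (iii), every fire meeting $B_{W\rho}$ up to time $t(W^3\rho)$ is ignited in $B_{W^2\rho}$, and so is $\mu$-small. Thus $D\subseteq\eta_{t_c}$ by (3.1). No such fire can contain $D$, whose diameter exceeds $8\rho$.

2. A fire that meets $J$ during $(t_c,T)$ avoids the circuit, so it is ignited in $J$. Together with the proof of part 1, this shows that all fires meeting $J$ up to time $t$ are $\mu$-small. Apply (3.1).

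3. The set $G$ in (i) lies in $B_\rho\subseteq J$. If $T>t(\mu)$, then $G\subseteq\eta_{t(\mu)}$ by part 2, and the trigger applies.

4. By (v) and the hypothesis, the fire in $\mathsf R(a,b)$ is ignited outside $B_{\Psi(a)/W}$. It meets $B_b$ after time $t(b)$, so Lemma 4.1 gives the first claim. That claim applies to the seal in (i), so part 3 gives $T\le t(\mu)$. ∎

We use the lemma with two choices of parameters. Put $\beta=4/\alpha$ and $h(m)=\log(\Psi(m)/m)$, and fix a large integer constant $W_*$. Call $(a,b)$ *admissible* if $1\le a\le b$ and
$$\log(b/a)\le3\ell^{1/4},\qquad h(b)\ge\ell^{1/2}/4.$$
For admissible pairs, $\Psi(a)/b$ exceeds every fixed power of $\ell$ by (2.3), and $b\le C\zeta^{-2}$ by (2.4). Hence (5.1) holds for both choices below when $\zeta$ is small.

**Stopping.** Define $\mathsf{Stop}(a,b)=\mathsf E(W_*,\,2b,\,W_*^{-3}\Psi(a))$. By (5.2) and (2.3),
$$\mathbb P(\mathsf{Stop}(a,b))\ge c\,(a/b)^{3/2}.\tag{5.3}$$

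**Moving.** For an integer $W\in[W_*,\ell]$, put
$$\mu=W^\beta b,\qquad\rho=W^{-3}\Psi(\mu),\qquad a'=W^{-2}\Psi(a),\qquad b'=\Psi(\mu).$$
By (2.3), $\rho\ge cW\Psi(b)\ge Wa'$. By (5.1), $a'\ge\mu$. Define
$$\mathsf M_W(a,b)=\mathsf E(W,\mu,\rho)\cap\mathsf G(a',W,4W\rho).$$
This event depends only on clocks in $A(b,b')$. Since $\varepsilon(b)/\varepsilon(\mu)\ge cW^8$, we get from (5.2), Lemma 4.3 and (2.3) that
$$\mathbb P(\mathsf M_W(a,b)^c)\le CW^{-c},\qquad\log\frac{b'}{a'}\le\frac34\log\frac ba+C\log W.\tag{5.4}$$

Let $\mathsf N$ be the event that, for every dyadic $m\ge1$ with $h(m)\ge\ell^{1/2}/5$, there is no $m$-spark in the ball of radius $m\exp(4\ell^{1/4})$ around $0$. There are at most $C\ell$ such $m$. By Lemma 2.1,
$$\mathbb P(\mathsf N^c)\le e^{-c\sqrt\ell}.$$

**Lemma 5.2.** *Let $(a,b)$ be admissible, and suppose $\mathsf N$ and $\mathsf R(a,b)$ occur. Then $\mathsf{Stop}(a,b)$ does not occur. If $\mathsf M_W(a,b)$ occurs, then so does $\mathsf R(a',b')$.*

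*Proof.* Take the dyadic $m\in(a/2,a]$. By (2.3), $h(m)\ge h(b)-C$. So on $\mathsf N$ there is no $a$-spark in $B_{3\ell^\beta b}$, and Lemma 5.1 applies to both choices of parameters.

Suppose $\mathsf{Stop}(a,b)$ occurs. Then $D$ is a seal in $A(4\rho,W_*\rho)$, with $W_*\rho\le\Psi(a)/W_*$. By part 4 of Lemma 5.1 it closes by time $t(\mu)<t(b)$. This contradicts the first claim of that part.

Now suppose $\mathsf M_W(a,b)$ occurs. Parts 1 and 4 give $t(b')<T\le t(\mu)$. We claim that $T\le t(a')$.

Suppose not. The event $\mathsf G(a',W,4W\rho)$ provides a connected subset of $\xi^{a'}_{t(a')}$ that leaves $B_{W\rho}$ and contains a $t(a')$-seal $D'$ in $A(4a',Wa')\subseteq J$. It therefore contains a path within $J$ from $D'$ to the circuit of $D$. By part 2, this path and $D'$ are occupied at time $t(a')$. So $D'$ burns together with $D$, at time $T<t(b)$. Since $Wa'=\Psi(a)/W$, this contradicts part 4.

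Hence $T\in(t(b'),t(a')]$. The fire at time $T$ contains $D$, so it meets $B_{b'}$ and has diameter greater than $2a'$. It is therefore caused by an $a'$-spark. ∎

### 5.2 Iteration

Let $\gamma\in(0,1/4]$, to be chosen below, and put
$$r=e^{\ell^\gamma},\qquad (a_0,b_0)=(1,r^2),\qquad K=\Big\lfloor\frac{\log\ell}{2\log(1/\alpha)}\Big\rfloor .$$
Outside an event of probability $C\zeta r^4+Cr^{-c}$, there is no ignition in $B_{r^2+1}$ by time $t_*$, and $A(r,r^2)$ is blocked at time $t(r^2)$. In that case, any fire meeting $B_r$ by time $t_*$ makes $\mathsf R(a_0,b_0)$ occur.

Define a chain of at most $K$ steps from the clocks alone. In state $(a_k,b_k)$:

- If $\mathsf{Stop}(a_k,b_k)$ occurs, the chain *stops*.
- Otherwise, take the least integer $W\in[W_*,\ell]$ for which $\mathsf M_W(a_k,b_k)$ occurs, and *move* to the corresponding pair $(a_{k+1},b_{k+1})=(a',b')$.
- If there is no such $W$, the chain *fails*.

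**All possible states are admissible.** Put $w_k=\log(b_k/a_k)$. By (5.4), $w_k\le w_0+C\log\ell\le3\ell^{1/4}$. Next, (2.3) gives
$$0\le\log(b'/b)\le h(b)+C\log\ell,\qquad h(b')\ge h(b)-(1-\alpha)\log(b'/b)-C.$$
So $h(b_{k+1})\ge\alpha h(b_k)-C\log\ell$. Since $h(b_0)\ge\ell/3$ and $\alpha^K\ge\ell^{-1/2}$, induction gives $h(b_k)\ge\ell^{1/2}/4$ for all $k\le K$.

By Lemma 5.2, on $\mathsf N\cap\mathsf R(a_0,b_0)$ the chain never stops. It either fails or makes $K$ moves.

**Each step uses fresh clocks.** Fix the values of $W$ used in the first $k$ moves. This fixes the states up to $(a_k,b_k)$. The radius $b'$ is increasing in $W$ and is at least $\Psi(2b)$. So the event that the chain makes exactly these moves depends only on clocks in $B_{b_k}$. The next step depends only on clocks outside $B_{b_k}$. Therefore (5.3) and (5.4) hold conditionally on the history of the chain.

In particular, the chain fails with probability at most $CK\ell^{-c}$. Also, for some constant $C_1$,
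$$\mathbb E[w_{k+1}\mathbf 1_{\text{move}}\mid\text{history}]\le\tfrac34w_k+C_1,\qquad\mathbb P(\text{move}\mid\text{history})\le1-ce^{-3w_k/2}.$$

**The chain is unlikely to make $K$ moves.** Put $\kappa=ce^{-12C_1}$ and $M=2C_1/\kappa$. Let $X_k=w_k+M$ if the chain makes at least $k$ moves, and $X_k=0$ otherwise. After $k$ moves,
$$\mathbb E[X_{k+1}\mid\text{history}]\le\begin{cases}\frac78w_k+M,&w_k\ge8C_1,\\[2pt] \frac34w_k+(1-\kappa/2)M,&w_k<8C_1.\end{cases}$$
Both expressions are at most $(1-c)X_k$. Hence
$$\mathbb P(K\text{ moves})\le \frac{\mathbb EX_K}M\le C\ell^{\gamma}(1-c)^K\le C\ell^{\gamma-c_1},$$
where $c_1>0$ does not depend on $\gamma$.

Take $\gamma=\min(1/4,c_1/2)$ and add the error terms. We find that some site of $B_r$ burns by time $t_*$ with probability at most $\ell^{-c}$. This proves the upper bounds in Theorems 1 and 2. ∎

## 6. The lower bound

We force a nested sequence of seals to close, at a constant cost for each scale.

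Fix a large constant $W$. Put
$$m_0=2,\qquad m_{k+1}=W^{-3}\Psi(m_k),\qquad n_k=m_{k+1}/W,\qquad q_k=m_{k+1}/m_k.$$
Then $q_0\asymp W^{-3}\zeta^{-1/2}$. By (2.3), $cq_k^\alpha\le q_{k+1}\le Cq_k^{3/4}$ whenever $q_k\ge1$. Let $K$ now be the first index with $q_{K+1}<W^4$. For $W$ large and $\zeta$ small,
$$1\le K\le C\log\ell,\qquad q_0,\dots,q_K\ge W^4,\qquad q_K\le C(W).$$
By (2.4), all the sets used below lie in $B_{\zeta^{-3}}$.

**The events.** For $1\le k\le K$, let $\mathsf H_k$ be the event that:

- (a) $\mathsf G(m_k,W,n_k)$ occurs;
- (b) $A(n_{k-1},m_k)$ is blocked at time $t(m_k/2)$;
- (c) there is no $m_k$-spark in $A(Wm_k,Wm_{k+1})$.

In $\mathsf H_1$ we also require that there is no ignition in $B_{Wm_1}$ by time $t(2)$. By (P1) and Lemmas 2.1 and 4.3, $\mathbb P(\mathsf H_k^c)\le CW^{-c}\le1/8$.

Apart from this extra requirement on ignitions, $\mathsf H_k$ depends only on clocks in $A(n_{k-1},2Wm_{k+1})$. Thus $\mathsf H_k$ is independent of the family of $\mathsf H_j$ with $|j-k|\ge2$.

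Let $\mathsf H_0$ be the event that the cluster of $0$ in $\omega_{t(2)}\cap B_{n_0}$ has at least $cn_0^2$ sites. Since $t(2)$ is a fixed supercritical time, $\mathbb P(\mathsf H_0)\ge c$. This event is independent of $\mathsf H_1,\dots,\mathsf H_K$.

Let $\mathsf O$ be the event that $A(m_{K+1}/2,m_{K+1})$ is blocked at time $t(m_K)$. By (P1), $\mathbb P(\mathsf O)\ge c(W)$.

**Their probability.** The only requirement that shares clocks with $\mathsf O$ is (c) for $k=K$. Given the ignitions, both are decreasing events in the growth process. By Harris, conditioning on $\mathsf O$ preserves the bounds $\mathbb P(\mathsf H_k^c)\le1/8$. It also preserves the independence properties above.

The Lovász local lemma, with weights $1/2$ and at most two neighbours per event, now gives
$$\mathbb P(\mathsf O\cap\mathsf H_0\cap\dots\cap\mathsf H_K)\ge c(W)\,2^{-K}.$$

We further require the triggers $\mathsf T(m_k,W,n_k;m_k/2)$ for $1\le k\le K$, and an ignition of the cluster in $\mathsf H_0$ during $(t(2),t_*]$. These concern the disjoint space-time regions
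$$A(n_k/4,n_k/2)\times(t(m_k),t(m_k/2)]\quad(1\le k\le K),\qquad B_{n_0}\times(t(2),t_*].$$

No $\mathsf H_j$ depends on ignitions in these regions. Indeed, for $j<k$ the event $\mathsf H_j$ depends only on clocks in $B_{2Wm_k}\subseteq B_{n_k/4}$. For $j\ge k$, it involves ignitions outside $B_{Wm_1}$ only up to time $t(m_k)$. None of these events involves ignitions after time $t(2)$.

So the $K+1$ further requirements are conditionally independent. Since $n_k=W^{-4}\Psi(m_k)$, each has conditional probability at least $c(W)$: use (4.1) for $k\geq1$, and $\zeta n_0^2\ge c(W)$ for $k=0$. All our events therefore hold together with probability at least $c(W)^{K}\ge\ell^{-C}$.

**On these events the origin burns.** Condition (c) and the extra requirement in $\mathsf H_1$ imply that, for each $k\le K$, there is no $m_k$-spark in $B_{Wm_{k+1}}$. We prove the following by downward induction on $k$.

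> $(*_k)$ No fire ignited outside $B_{Wm_{k+1}}$ meets $B_{n_k}$ by time $t(m_k)$.

The event $\mathsf O$ gives $(*_K)$. Assume $(*_k)$ with $k\ge1$. All fires meeting $B_{n_k}$ by time $t(m_k)$ are then $m_k$-small. By (3.1), the set $G$ in (a) is occupied at time $t(m_k)$. Because of the trigger, its seal closes by time $t(m_k/2)$.

A fire ignited outside $B_{Wm_k}$ cannot meet $B_{n_{k-1}}$ up to time $t(m_k/2)$, by (b). It cannot do so during $(t(m_k/2),t_*]$ either, by Lemma 4.1. This proves $(*_{k-1})$.

By $(*_0)$ and $\mathsf H_1$, no fire meets $B_{n_0}$ by time $t(2)$. So the cluster in $\mathsf H_0$ is occupied at time $t(2)$. One of its sites is ignited during $(t(2),t_*]$, so the origin burns by time $t_*$. This completes the proofs of Theorems 1 and 2. ∎

## 7. Proof of Corollary 3

1. By Theorem 1, with probability tending to 1 the sets $\eta_t$ and $\omega_t$ agree on $B_r$, where $r=e^{\ell^c}$. This ball determines whether the cluster of the origin has at least $r$ sites.

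2. For $s>0$,
$$\mathbb P(0\text{ burns by time }t_c+\delta)\ge\mathbb P(|\mathcal C_t|\ge s/\zeta)\,\big(1-e^{-s(t_c+\delta-t)}\big).$$
Apply Theorem 1, taking $s$ to be a sufficiently small negative power of $\ell$.

3. Take $t_*=t$, and consider the deterministic sequence $(a_k,b_k)_{k\le K}$ of Section 5.2 obtained by using $W=\lfloor\ell\rfloor$ at every step. With probability $1-o(1)$, the event $\mathsf N$ and all the events $\mathsf M_W(a_k,b_k)$ occur. By parts 1 and 3 of Lemma 5.1, a circuit around the origin then burns in each of the disjoint intervals $(t(b_{k+1}),t(b_k)]$. There are $K\ge c\log\ell$ of these intervals. ∎
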